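\documentclass[11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsfonts,amssymb}

\title{The spectral gap of modular pants graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{dff}{Definition}[section]

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\MP}{\mathcal{MP}(\Sigma_g)}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We study the expansion of the quotient of the pants graph of a closed genus $g$ surface by the mapping class group. We prove that the spectral gap and the conductance of its random walk have order exactly $1/g$. In other words, if every curve moves at rate one, the relaxation time is bounded independently of the genus. We also show that the graphs of Whitehead moves on labelled cubic graphs have Cheeger constant and first eigenvalue bounded away from zero, and that the moduli spaces of tropical curves satisfy a uniform Poincar\'e inequality. The lower bounds come from a renormalization argument based on slightly supercritical percolation.
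\end{abstract}

\maketitle

\section{Introduction}

The pants graph of a closed surface $\Sigma_g$ is a coarse model for Teichm\"uller space with the Weil--Petersson metric \cite{Bro}. Its quotient by the mapping class group, the modular pants graph $\MP$, is one of the tools used to study the shape of moduli space in large genus \cite{CP,RT}. The vertices of $\MP$ are the connected cubic graphs with $3g-3$ edges, where loops and multiple edges are allowed, and its edges are Whitehead moves. It has $g^{g+o(g)}$ vertices and its diameter is of order $g\log g$ (see \cite{RT}). Parlier and Petri \cite{PP} showed that its graph genus is comparable to its number of edges.

A large genus does not exclude bottlenecks. The finer question of whether these graphs are expanders appears in a problem list of Rafi, and is attributed to McMullen in \cite{Li}. The results so far are upper bounds on the expansion. Only a bounded number of moves can destroy a given bridge or short cycle. Grave de Peralta and Kolpakov \cite{GK} used this to show that the conductance, in which the boundary of a set is divided by the degree, is $O(1/g)$. Li \cite{Li} showed that the unnormalized Laplacian has increasingly many bounded eigenvalues. He asked whether there are worse bottlenecks, that is, whether the first eigenvalue and the Cheeger constant tend to zero, for labelled or for unlabelled cubic graphs \cite[Problems 5.3 and 5.4]{Li}.

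Our main result is a matching lower bound. The random walk on $\MP$ chooses one of the $3g-3$ curves uniformly. If that curve lies between two distinct pairs of pants, it is replaced by a curve that splits the four surrounding cuffs into two pairs, in one of the three possible ways chosen uniformly.

\begin{thmA}
There are constants $c,C>0$ such that, for all $g\geq 2$, the spectral gap and the conductance of the random walk on $\MP$ lie between $c/g$ and $C/g$. In particular, its mixing time is $O(g^2\log g)$.
\end{thmA}

The closest lower bounds in the literature concern the flip chain of Mahlmann and Schindelhauer \cite{MS}, which performs the same move on simple regular graphs. The published bounds on its mixing time are polynomials of high degree \cite{FGMS,CDGH}. That chain is known to produce an expander in quasilinear time when the degree grows with the number of vertices \cite{Gia}, but this does not bound its own spectral gap.

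For even $n$, let $\WW_n$ be the simple graph whose vertices are the connected cubic multigraphs on $\{1,\dots,n\}$, two of them being adjacent if they differ by a Whitehead move. The next theorem settles both of Li's problems in the labelled case.

\begin{thmB}
The first positive Laplace eigenvalue and the Cheeger constant of $\WW_n$ are bounded above and below by positive constants that do not depend on $n$.
\end{thmB}

The stationary measure in Theorem A is the orbifold measure, which weighs a cubic graph by the inverse of its number of automorphisms. We do not settle the variant in which all vertices and edges of the unlabelled simple graph have weight one. For the counting measure we only treat sets of positive density, with moves counted with multiplicity (Corollary \ref{cor_count}).

There is also a continuous statement. The moduli space $M_g^{\mathrm{trop}}$ of tropical curves is glued from Euclidean orthants of edge lengths, one for each vertex of $\MP$. We give it the probability measure obtained by choosing the graph according to the orbifold measure, and the edge lengths independently and exponentially with mean one.

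\begin{thmC}
There is a constant $C$ such that for all $g\geq2$ and all Lipschitz functions $f$ on $M_g^{\mathrm{trop}}$,
$$
\Var f\leq C\,\EE\,|\nabla f|^2 .
$$
\end{thmC}

All three results follow from one inequality, Theorem \ref{thm_main}. The difficulty is that a function can be concentrated on very atypical cubic graphs, so it is not enough to know that most cubic graphs are expanders. We proceed by deleting edges in random order. What remains is, up to subdivision and pruning, a union of smaller random cubic graphs. The variance lost in one deletion involves only averages over these graphs, and for averages typical expansion suffices.

We stop when a fraction $\frac12+\eps$ of the edges is left. The edges of the smaller graphs are then paths of length about $\eps^{-1}$, so a move on one of them costs about $\eps^{-2}$ in the original Dirichlet form. On the other hand, only a fraction about $\eps^3$ of the vertices are still trivalent. This leads to an inequality $\Lambda\leq C+\frac12\Lambda$ for the best Poincar\'e constant $\Lambda$. For this to work, the percolation estimates have to hold at every vertex of every cubic graph. The main one, Theorem \ref{thm_tree}, may be useful elsewhere.

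Decomposing a variance by revealing information step by step is the martingale method of Lu and Yau \cite{LY} (see \cite{CE} for a general framework), and the comparison of Dirichlet forms along paths is that of \cite{DS}. The exponents above are familiar from the emerging giant component of a random graph \cite{DKLP}. Our percolation estimates use ideas from \cite{AKN} and \cite{OS}.

Section 2 contains the definitions and the statement of the main inequality. Sections 3 and 4 develop the two probabilistic tools, on random cubic graphs and on percolation. They are combined in Section 5, and Theorems A, B and C are deduced in Section 6.

\section{Preliminaries}

Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line, and $u\asymp v$ means $cv\leq u\leq Cv$.

\subsection{Spectral gaps}

The Cheeger constant $h(G)$ of a finite connected graph $G$ is the minimum of $|\partial S|/|S|$ over non-empty sets $S$ of at most half of the vertices, where $\partial S$ is the set of edges leaving $S$. The Poincar\'e constant of $G$ is the least $K$ such that
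$$
\sum_x(\varphi(x)-\bar\varphi)^2\leq K\sum_{\text{edges }xy}(\varphi(x)-\varphi(y))^2
$$
for all $\varphi$, where $\bar\varphi$ is the mean. It is the inverse of the first positive Laplace eigenvalue $\lambda_1(G)$. Cheeger's inequalities say that $h^2/(2\Delta)\leq\lambda_1\leq2h$, where $\Delta$ is the maximal degree. The Poincar\'e constant of a Cartesian product is the larger of those of its factors.

For a reversible Markov chain $P$ with stationary measure $\pi$, the spectral gap is the infimum of $\langle f,(I-P)f\rangle_\pi/\Var_\pi f$. The conductance is the minimum of $\pi(S)^{-1}\sum_{x\in S,y\notin S}\pi(x)P(x,y)$ over the sets with $0<\pi(S)\leq\frac12$. The gap is at most twice the conductance. See \cite{LP} for background.

\subsection{Whitehead moves}

Let $E$ be a set of $m$ edge labels, where $m$ is a positive multiple of $3$. Each $e\in E$ has two half-edges $e^+$ and $e^-$, and $\bar x$ denotes the half-edge opposite to $x$. A partition of the half-edges into triples is a cubic graph, whose vertices are the triples. We write $X(E)$ for the set of those partitions that are connected.

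\begin{dff}
Let $a$ be an edge with distinct endpoints $\{a^+,b,d\}$ and $\{a^-,b',d'\}$. A Whitehead move at $a$ exchanges one of $b,d$ with one of $b',d'$. For $f:X(E)\to\mathbb R$, let $D_af(\Gamma)$ be the sum of $(f(\Gamma)-f(\Gamma'))^2$ over the four moves $\Gamma\to\Gamma'$ at $a$. If $a$ is a loop, let $D_af(\Gamma)=0$.
\end{dff}

Theorem B requires us to allow weights on \emph{short cycles}, by which we mean cycles of length $1$ or $2$.

\begin{dff}
A pattern is a collection $\TT$ of subsets of $E$ of size $1$ or $2$. The weight of $\Gamma$ is $w(\Gamma)=2^k$, where $k$ is the number of short cycles of $\Gamma$ whose edge set belongs to $\TT$. The symbols $\PP$, $\EE$ and $\Var$ refer to the probability measure on $X(E)$ proportional to $w$, and
$$
\DD(f)=\EE\sum_{a\in E}D_af .
$$
\end{dff}

Graphs that differ in a bounded number of triples have comparable weights, a fact we will use freely. Our aim is the following inequality.

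\begin{thm}\label{thm_main}
For all $E$, all patterns and all $f:X(E)\to\mathbb R$, we have $\Var f\leq C\,\DD(f)$.
\end{thm}

We first record a local form of connectivity.

\begin{lem}\label{lem_conn}
Suppose that $F\subset E$ spans a connected subgraph in both $\Gamma$ and $\Gamma'$, and that the triples containing no half-edge of $F$ are the same in both graphs. Then $\Gamma$ and $\Gamma'$ are joined by moves at edges of $F$.
\end{lem}

\begin{proof}
The triples that meet $F$ form two connected trivalent graphs with the same legs and the same number of edges. These are dual to pants decompositions of the same bordered surface. Its pants graph is connected \cite{HT,Hat}, so we may assume that $\Gamma'$ is obtained from $\Gamma$ by permuting and reversing the labels in $F$.

Such relabellings act on the equivalence classes generated by the moves at edges of $F$. It is enough to check that reversals, and transpositions of adjacent edges, fix the class of $\Gamma$. Reversing a loop does nothing, and any other edge is reversed by two moves. Up to reversals, transposing two parallel edges does nothing, and one move makes a loop parallel to its adjacent edge. Finally, two edges forming a path are transposed by the five moves of the pentagon relation.
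\end{proof}

Taking $F=E$, we see that the best constant $\Lambda_m$ in Theorem \ref{thm_main}, over all patterns and all $E$ with $|E|\leq m$, is finite.

Call $\Gamma$ and $\Gamma'$ \emph{$e$-close} if the hypothesis of Lemma \ref{lem_conn} holds for some $F\ni e$ with $|F|\leq4$. We measure distances between edges in the line graph and set $\DD_e(f)=\EE\sum_{d(a,e)\leq3}D_af$. Two $e$-close graphs are joined by boundedly many moves within distance $3$ of $e$, and each move is used for boundedly many pairs. Hence
\begin{equation}\label{eq_close}
\EE\sum_{\Gamma'\ e\text{-close to }\Gamma}(f(\Gamma)-f(\Gamma'))^2\leq C\,\DD_e(f),\qquad \sum_e\DD_e(f)\leq C\,\DD(f).
\end{equation}

\subsection{Cores and kernels}\label{sec_kernel}

Let $A\subset E$ and call its edges \emph{open}. The \emph{core} of $(\Gamma,A)$ is the largest open subgraph of minimal degree at least $2$. Its vertices of degree $3$ are the \emph{nodes}. A \emph{strand} is a path in the core, possibly closed, that runs from a node to a node and has no node in its interior. Each component of the core that contains a node is a subdivision of a connected cubic graph, which we call a \emph{kernel}. The edges of a kernel are strands, and the two half-edges of a strand are its first and last half-edges in $\Gamma$. We use the same letter $K$ for a kernel and for its set of strands.

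Suppose we regroup the half-edges of each kernel into triples, in any way that keeps it connected. This does not change the strands or their division into kernels. The graphs obtained in this way form the \emph{$A$-class} of $\Gamma$, which is a copy of $\prod_KX(K)$.

A short cycle of $\Gamma$ that contains no node is present throughout the class. One that contains a node lies in the core, and is a short cycle of a kernel. Therefore, \emph{conditionally on the class, the kernels are independent and each has the law given by a pattern}. The pattern of $K$ consists of the sets of strands whose union belongs to $\TT$. We write $\Var_Kf$ for the variance of $f$ when $K$ is resampled from this law and all other triples are kept.

If an edge $e$ lies on no strand, then removing it from $A$ does not change the kernels. If it lies on a strand $s$ of $K$, then $K$ is replaced by the kernels of $(K,K\setminus\{s\})$. There are at most two of these, and they have fewer strands than $K$.

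\section{Random cubic graphs}

The goal of this section is to bound the variance that is lost when a single edge is deleted.

\subsection{Cuts and short cycles}

Put $\rho(\Gamma)=h(\Gamma)^{-2}\geq1/9$. Let $N(\Gamma)\geq2$ be the number of vertex sets $S$ with $|\partial S|\leq2$, including the two trivial ones. For a half-edge $x$, let $\chi_x$ be the indicator that its edge lies on a short cycle.

\begin{lem}\label{lem_moments}
For all $E$ and all patterns:
\begin{enumerate}
\item $\PP(\Gamma)\asymp w(\Gamma)/|X(E)|$;
\item $\EE[\rho N]\leq C$, and a given edge is a bridge with probability at most $Cm^{-1/2}$;
\item $\EE\chi_x\leq C/m$, and $\sum_x\big(\EE[F\chi_x]\big)^2\leq Cm^{-1}\EE F^2$ for every function $F$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $m$ is large. We start with a count in the manner of Bollob\'as \cite{Bol}. Take a uniform partition into $n=2m/3$ triples, not necessarily connected. Up to isomorphism this is the configuration model. For $s\leq n/2$ and $i=(3s+j)/2$, the expected number of sets of $s$ vertices with $j$ boundary edges is
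$$
\binom ns2^j\binom mi\binom ij\binom{3n}{3s}^{-1}\leq2^j\binom{3s}j\Big(\frac sn\Big)^{(s-j)/2}.
$$
Here we used $\binom mi^2\leq\binom{3n}{3s+j}\leq(n/s)^j\binom{3n}{3s}$, $\binom{3n}{3s}\geq\binom ns^3$ and $\binom ns\geq(n/s)^s$. For a small enough $\eta\leq1/32$, the sum over $0\leq j\leq\eta s$ is at most $(s/n)^{s/4}$. So the graph is connected with probability tending to $1$. In a connected graph, $|\partial S|<\eta|S|$ forces $|S|>32$. Hence $h<\eta$ has probability $O(m^{-8})$ under the uniform measure on $X(E)$, whose expectation we denote by $\EE_0$.

Let $Y$ be the number of short cycles. They are vertex-disjoint in a connected graph with $m>3$. In the configuration model, the expected number of ordered $k$-tuples of disjoint short cycles is at most $18^k$. Indeed, there are $2^k$ choices of lengths, and each of the at most $2k$ vertices contributes a factor of the form $6(n-i)/(3n-2i-1)\leq3$. Thus $\EE_08^Y=\sum_k7^k\,\EE_0\binom Yk\leq C$. As $1\leq w\leq2^Y$, this proves (1). It also gives $\EE|F|\leq C(\EE_0F^2)^{1/2}$ for all $F$.

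Let $Y'$ be the number of cycles of length at most $2/\eta$. It has bounded moments under $\EE_0$ (see the proof of \cite[Theorem 9.5]{JLR}). If $h\geq\eta$, the smaller side of a cut with at most two edges has at most $2/\eta$ vertices and at most two components, each containing a cycle. So $\rho N\leq C(1+Y')^2$ in this case, and $\rho N\leq Cm^4$ in any case. Hence $\EE_0[\rho^2N^2]\leq C$. By symmetry, a given edge is a bridge with uniform probability at most $\EE_0N/m$. This proves (2).

Finally, $\sum_y\chi_y\leq4Y$, so by symmetry
$$
\sum_y\EE[\chi_x\chi_y]\leq4\,\EE_0[\chi_xY2^Y]\leq Cm^{-1}\,\EE_0[Y^22^Y]\leq C/m .
$$
The Gram matrix of the functions $\chi_x$ therefore has norm at most $C/m$, which gives (3).
\end{proof}

For a connected cubic graph $H$, let $H^\sharp$ be the graph on the half-edges of $H$ that has a triangle on each triple and an edge for each pair $\{x,\bar x\}$. Rounding a set of half-edges to a union of triples shows that $h(H^\sharp)\geq c\,h(H)$. So $H^\sharp$ has Poincar\'e constant at most $C\rho(H)$.

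If the edge of $x$ is not a bridge, the same bound holds after we detach the edge $x\bar x$ from the triangle of $x$ and leave it pendant. Indeed, deleting an edge that is not a bridge at most halves the Cheeger constant, and adding one pendant vertex lowers it by at most a bounded factor.

\subsection{Deleting one edge}

\begin{prp}\label{prp_edge}
Let $m$ be large enough, let $e\in E$ and let $\tau$ denote the $(E\setminus\{e\})$-class. Then for all patterns and all $f$,
$$
\Var\big(\EE[f\mid\tau]\big)\leq C\,\DD_e(f)+Cm^{-2}\Var f .
$$
\end{prp}

\begin{proof}
Assume that $\EE f=0$, and put $\Phi=\EE[f\mid\tau]$ and $B=\DD_e(f)+m^{-2}\EE f^2$. The idea is to slide the two ends of $e$ around the rest of the graph.

Let $\alpha,\beta$ be half-edges of distinct edges $a,b\neq e$. Let $H$ be a cubic graph on $E\setminus\{e,a,b\}$ and let $x,y$ be half-edges of $H$, possibly equal. Replace $y$ by $\bar\beta$ in its triple and add the triple $\{y,\beta,e^-\}$. Then replace $x$ by $\bar\alpha$ in its current triple and add the triple $\{x,\alpha,e^+\}$. Call the result $\Gamma(\alpha,\beta;H;x,y)$. A graph has at most four such descriptions, since it determines $H$, $x$ and $y$ once $\alpha$ and $\beta$ are chosen.

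We use this construction when $H$ is connected, and when $H=J\sqcup I$ has two components with $x\in J^\sharp$ and $y\in I^\sharp$. Suppressing $\alpha$ and $\beta$, write $f_H(x,y)=f(\Gamma(\alpha,\beta;H;x,y))$. Let $Q_H$ be the sum of the squared differences of $f_H$ along the edges of $H^\sharp\times H^\sharp$, or of $J^\sharp\times I^\sharp$ respectively.

Moving $x$ to a neighbour in $H^\sharp$ produces an $e$-close graph: take for $F$ the edges $e,a,b$ and the edge of $x$. The same holds for $y$. Moreover, $\Gamma(\alpha,\beta;H;x,y)$ has probability comparable to $\nu(H)=w(H)/|X(E)|$. So \eqref{eq_close} gives
\begin{equation}\label{eq_Q}
\sum_{\alpha,\beta,H}\nu(H)\,Q_H\leq C\,\DD_e(f),\qquad\sum_{\alpha,\beta,H}\nu(H)\sum_{x,y}f_H(x,y)^2\leq C\,\EE f^2 .
\end{equation}
Call a class \emph{splitting} if $e$ is a bridge with no loop at either end.

\medskip
\emph{Step 1: classes that are not splitting.} Fix a quadruple $q=(\alpha,\beta,x,y)$. As $H$ ranges over the connected graphs, $\Gamma(\alpha,\beta;H;x,y)$ ranges bijectively over one class, which we associate with $q$. Every class in which $e$ is neither a loop nor a bridge arises in this way. (If $e$ has a parallel edge, take $x=y$.)

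If $e$ is a loop or is adjacent to a loop, then the two triples that are not nodes are the ends of the bridge leading to that loop. A fixed move at this bridge maps the class bijectively to one in which $e$ has a parallel edge, and we associate it with the quadruples of that class.

Every non-splitting class is now associated with some quadruple, and every quadruple with boundedly many classes. For an associated pair $(\tau,q)$, the member $\Gamma_\tau(H)$ of $\tau$ that corresponds to $H$ is $e$-close to $\Gamma(\alpha,\beta;H;x,y)$. By Lemma \ref{lem_moments}(1), each of these classes has probability comparable to $z=|X(E\setminus\{e,a,b\})|/|X(E)|$.

Let $\EE'$ be the expectation over connected $H$ for the restriction of $\TT$ to $E\setminus\{e,a,b\}$. Let $F(H)$ be the mean of $f_H$, and put $\psi(\alpha,\beta)=\EE'F$. The pattern that governs $H$ given $\tau$ differs from this restriction only on sets that contain the edge of $x$ or of $y$. By the first part of Lemma \ref{lem_moments}(3), the relative density $r$ of the two laws therefore satisfies $|r-1|\leq C(\chi_x+\chi_y+1/m)$. We have
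$$
\Phi(\tau)-\psi(\alpha,\beta)=\EE'\big[r\,(f(\Gamma_\tau(H))-F)\big]+\EE'\big[(r-1)F\big].
$$
Since $\EE'\rho\leq C$, the Cauchy--Schwarz inequality bounds the square of this by a constant times
$$
\EE'\big(f(\Gamma_\tau(H))-f_H(x,y)\big)^2+\EE'\,\frac{(f_H(x,y)-F)^2}{\rho(H)}+\Big(\EE'\big[|F|(\chi_x+\chi_y+\tfrac1m)\big]\Big)^2 .
$$
Summed over $x$ and $y$, the second term is at most $C\,\EE'Q_H$, by the Poincar\'e inequality on $H^\sharp\times H^\sharp$. By Lemma \ref{lem_moments}(3), the third sums to at most $C\,\EE'F^2\leq Cm^{-2}\sum_{x,y}\EE'f_H(x,y)^2$. Using \eqref{eq_close} for the first term and \eqref{eq_Q} for the other two, we obtain
\begin{equation}\label{eq_psi}
z\sum_{(\tau,q)}\big(\Phi(\tau)-\psi(\alpha,\beta)\big)^2\leq CB .
\end{equation}

Call two pairs $(\alpha,\beta)$ and $(x,y)$ disjoint if they involve four different edges. In that case $(\alpha,\beta,x,y)$ and $(x,y,\alpha,\beta)$ describe the same class. So \eqref{eq_psi} implies that $z\sum(\psi(u)-\psi(u'))^2\leq CB$, where the sum is over disjoint pairs $u,u'$. For any two pairs, at least half of all pairs are disjoint from both. Averaging over these intermediate pairs shows that the same bound holds for the sum over all $u,u'$. If $\psi_0$ is the mean of $\psi$, this says that $zm^2\sum_u(\psi(u)-\psi_0)^2\leq CB$. Together with \eqref{eq_psi}, we get
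\begin{equation}\label{eq_nonsplit}
\EE\big[(\Phi-\psi_0)^2;\ \text{not splitting}\big]\leq CB .
\end{equation}

\medskip
\emph{Step 2: splitting classes.} The graphs in these classes are the $\Gamma(\alpha,\beta;J\sqcup I;x,y)$, and their kernels are copies of $J$ and $I$. Put $W=\rho(J)\rho(I)N(J)N(I)$. By Lemma \ref{lem_moments}(2) and the independence of the kernels, $\EE[W\mid\tau]\leq C$. Hence $\Phi^2\leq C\,\EE[f^2/W\mid\tau]$, and
\begin{equation}\label{eq_W}
\EE[\Phi^2;\ \text{splitting}]\leq C\sum_{\alpha,\beta,J,I}\frac{\nu(J\sqcup I)}W\sum_{x,y}f_{J\sqcup I}(x,y)^2 .
\end{equation}
Call $(x,y)$ good if neither half-edge belongs to a bridge of $J\sqcup I$. The bridges of a cubic graph form a forest, so at least a ninth of the pairs are good. The Poincar\'e inequality on $J^\sharp\times I^\sharp$ then gives
\begin{equation}\label{eq_good}
\sum_{x,y}f_{J\sqcup I}(x,y)^2\leq C\rho(J)\rho(I)\,Q_{J\sqcup I}+C\sum_{(x,y)\text{ good}}f_{J\sqcup I}(x,y)^2 .
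\end{equation}

For a good pair, let $H$ be obtained from $J\sqcup I$ by exchanging $x$ and $y$ between their triples. Then $H$ is connected, and $\Gamma(\alpha,\beta;H;y,x)$ differs from $\Gamma=\Gamma(\alpha,\beta;J\sqcup I;x,y)$ by one move at $e$. Consider the half-edges of the larger of $J$ and $I$, together with $x$ and $y$. They span a subgraph $U$ of $H^\sharp$ with at least $m-3$ vertices, which is a copy of $J^\sharp$ or $I^\sharp$ with one edge detached. Its Poincar\'e constant is thus at most $C\rho(J)\rho(I)$. Comparing $f_H(y,x)$ with the mean of $f_H$ on $U\times U$, we find
\begin{equation}\label{eq_spread}
f_{J\sqcup I}(x,y)^2\leq2D_ef(\Gamma)+C\rho(J)\rho(I)\,Q_H+Cm^{-2}\sum_{x',y'}f_H(x',y')^2 .
\end{equation}

We need to know how often a given $H$ occurs. The vertices coming from $J$ form a set with two boundary edges in $H$, so at most $2N(H)$ choices of $(J,I,x,y)$ lead to $H$. For each of them, $H$ contains a subdivision of $J$ and a subdivision of $I$, because the pair is good. A vertex set with at most two boundary edges in $H$ thus restricts to such sets in $J$ and in $I$, and $N(H)\leq N(J)N(I)$. The sum of $1/(N(J)N(I))$ over these choices is therefore at most $2$.

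Since $\nu(H)\asymp\nu(J\sqcup I)$, inserting \eqref{eq_good} and \eqref{eq_spread} into \eqref{eq_W} and applying \eqref{eq_Q} yields
\begin{equation}\label{eq_split}
\EE[\Phi^2;\ \text{splitting}]\leq CB .
\end{equation}

By Lemma \ref{lem_moments}(2), the splitting classes have total probability at most $\frac12$. As $\EE\Phi=0$, it follows from \eqref{eq_nonsplit} and \eqref{eq_split} that $\psi_0^2\leq CB$, and then that $\EE\Phi^2\leq CB$.
\end{proof}

The error terms $Cm^{-2}$ are summable, which gives the form that we will use.

\begin{cor}\label{cor_edge}
There are a constant $r_0\geq3$ and numbers $\delta_m\in[0,1)$ with $\prod_m(1-\delta_m)\geq\frac12$ such that, for all $E$, $\TT$, $e$ and $f$,
$$
(1-\delta_m)\Var f\leq C\,\EE\sum_{d(a,e)\leq r_0}D_af+\EE\sum_K\Var_Kf ,
$$
where $K$ ranges over the kernels of $(\Gamma,E\setminus\{e\})$.
\end{cor}

\begin{proof}
Take $r_0$ large. For $m\geq r_0$, let $\delta_m=Cm^{-2}$ and write $\Var f=\Var(\EE[f\mid\tau])+\EE\Var(f\mid\tau)$. Apply Proposition \ref{prp_edge} to the first term, and the subadditivity of the variance for product measures to the second. For $m<r_0$, let $\delta_m=0$ and use $\Lambda_{r_0}<\infty$.
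\end{proof}

\section{Percolation on cubic graphs}

In this section $\Gamma$ is an arbitrary cubic graph and $v$ is one of its vertices. No constant depends on them. Under $\bP_q$, with expectation $\bE_q$, each edge is open independently with probability $q$. We let $0<\eps\leq\frac18$ and $p=\frac12+\eps$. Paths are self-avoiding, and the height of a tree is measured from $v$.

\subsection{Open paths}

The first estimate is the usual comparison with a branching process.

\begin{lem}\label{lem_arm}
The $\bP_p$-probability that there is an open path of length $r$ from $v$ is at most $C(\eps+\frac1{r+1})$.
\end{lem}

\begin{proof}
Let $u_r$ be the supremum of this probability over all graphs of maximal degree at most $3$ and all starting vertices of degree at most $2$. Harris' inequality gives
$$
u_{r+1}\leq1-(1-pu_r)^2\leq(1+2\eps)u_r-\tfrac14u_r^2 .
$$
By induction, $u_r\leq8\eps+4/(r+4)$. The probability in question is at most $3u_{r-1}$.
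\end{proof}

By the van den Berg--Kesten inequality \cite{BK}, the probability that there are several edge-disjoint open paths from $v$ of given lengths is at most the product of these bounds.

\subsection{Clusters that are trees}

We need to know that large clusters contain cycles. This does not follow from a comparison with a branching process, because a closed edge can have both ends in the cluster. We first show that a tree cluster is rarely tall.

\begin{lem}\label{lem_tall}
For $q\in[\frac12,\frac34]$, the $\bP_q$-probability that the cluster of $v$ is a tree with $V$ vertices and height at least $V^{0.55}$ is at most $C\exp(-V^{0.04})$.
\end{lem}

\begin{proof}
We may assume that $V$ is large. Let $r=\lceil C_1\sqrt V\log V\rceil$ for a large constant $C_1$. Explore the cluster generation by generation. Suppose that generation $S$ has just been found, and delete the earlier generations. The remaining edges have not been examined. We consider two events in the remaining graph.

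Let $Z$ be the event that the open edges incident to vertices at open distance less than $r$ from $S$ form, together with $S$, a forest that has at most $V$ vertices, has one vertex of $S$ in each component, and reaches distance $r$. This event is determined by the next $r$ rounds of the exploration.

Let $Z'\supset Z$ be the event that the cluster of $S$ has more than $V$ vertices or contains an open path of length $r$ starting in $S$. It is increasing, and it can be decided by examining at most $3V$ edges one after the other. Writing $\omega_e$ for the indicator that $e$ is open, we have
$$
\frac d{dq}\bP_q(Z')=\bE_q\Big[\mathbf 1_{Z'}\sum_{e\text{ examined}}\frac{\omega_e-q}{q(1-q)}\Big]\leq C\sqrt V\qquad\text{for }q\in[\tfrac14,\tfrac34],
$$
because the sum is a stopped martingale.

Now close each open edge independently with probability $\theta=2r^{-1}\log V$. On $Z$, all paths of the forest from $S$ to distance $r$ are broken with probability at least $1-Ve^{-\theta r}\geq\frac12$, and then $Z'$ fails. Thus, if $C_1$ is large enough,
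$$
\bP_q(Z)\leq2\big(\bP_q(Z')-\bP_{q(1-\theta)}(Z')\big)\leq C\theta\sqrt V\leq e^{-1}.
$$
The event in the lemma requires $Z$ to occur in $\lfloor V^{0.55}/r\rfloor\geq V^{0.04}$ successive blocks of $r$ generations.
\end{proof}

\begin{thm}\label{thm_tree}
Let $q\in[\frac12+\eps,\frac34]$ and $V\geq\eps^{-5/2}$. The $\bP_q$-probability that the cluster of $v$ is a tree with $V$ vertices is at most $C\exp(-V^{0.04})$.
\end{thm}

\begin{proof}
Again let $V$ be large. A \emph{chord} is a closed edge with both ends in the cluster. If there are $j$ chords, then exploring the cluster examines $2V+1-j$ edges, of which $V-1$ are open. When $j\leq\eps V$, the proportion of open edges is at most $\frac12+\frac\eps2$. Apply Hoeffding's inequality to the sequence of answers, with a union bound over its length. This case has probability at most $3V\exp(-\eps^2V/2)\leq3V\exp(-V^{0.2}/2)$.

By Lemma \ref{lem_tall}, it remains to treat trees that have height less than $V^{0.55}$ and more than $\eps V\geq V^{0.6}$ chords. Open $k=\lceil V^{0.04}\rceil$ of the chords. This can be done in at least $(V^{0.6}/k)^k$ ways, and it does not decrease the probability of the configuration. At most $3kV^{0.55}$ edges of the new cluster lie on cycles, and the original configuration is recovered by closing $k$ of them. So each new configuration arises at most $(3eV^{0.55})^k$ times. The probability of this case is therefore at most $(3ekV^{-0.05})^k\leq e^{-k}$.
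\end{proof}

Fix a constant $k_0\geq4$; the one we use later depends only on $r_0$. Call an open tree containing $v$ \emph{almost isolated} if at most $k_0$ other open edges meet it. Let $V(v)$ be the largest number of vertices, and $R(v)$ the largest height, of such a tree.

\begin{cor}\label{cor_tree}
We have $\bE_qV(v)^4\leq C(\eps)$ for all $q\in[p,1]$, where $C(\eps)$ depends only on $\eps$. Moreover, $\bP_p(R(v)\geq r)\leq Cr^{-3}$ for all $r\geq\eps^{-7/5}$.
\end{cor}

\begin{proof}
Let $T\ni v$ be a tree with $V$ vertices. There are at most $(V+3)^{k_0}$ sets $U$ of at most $k_0$ other edges meeting $T$. The open edges meeting $T$ are exactly those of $T\cup U$ with probability $q^i(1-q)^j$, where $i\leq V+k_0$ and $j\geq V/2-k_0$. For $q\leq\frac34$, this is at most $3^{k_0}$ times the probability that the cluster of $v$ is $T$. For large $V$ we have $i\leq3j$, so it is decreasing in $q$ on $[\frac34,1]$. The first claim now follows from Theorem \ref{thm_tree}.

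For the second, consider trees with $V$ vertices and height at least $r$. Lemma \ref{lem_tall} applies if $V^{0.55}\leq r$. Otherwise $V\geq\eps^{-5/2}$ and Theorem \ref{thm_tree} applies. The probability is thus at most $\sum_{V\geq r}CV^{k_0}\exp(-V^{0.04})\leq Cr^{-3}$.
\end{proof}

\section{The Poincar\'e inequality for Whitehead moves}

\subsection{Moves in the kernels}

Fix the set $A$ of open edges and an orientation of every possible strand. A \emph{long move} is a Whitehead move in a kernel of $(\Gamma,A)$. It takes place at a strand $s$ joining two distinct nodes. It exchanges a half-edge $b$ at the first node with a half-edge $b'$ at the last, and leaves the remaining half-edges $d$ and $d'$ in place. Writing $|x|$ for the length of the strand that ends in $x$, we call the move \emph{preferred} if
$$
\min(|d|,|d'|)\leq\min(|b|,|b'|).
$$
Let $D^A_sf(\Gamma)$ be the sum of the squared differences of $f$ over the long moves at $s$, and let $\widetilde D^A_sf(\Gamma)$ be the sum over the preferred ones. Let $L_s$ be the total length of the strands within distance $r_0$ of $s$ in its kernel. In the next statement, $\bE_q$ averages over $A$ and $\EE$ averages over $\Gamma$, independently.

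\begin{prp}\label{prp_long}\
\begin{enumerate}
\item For all $\eps\in(0,\frac18]$ and $q\in[\frac12+\eps,1]$, we have $\bE_q\EE\sum_sL_sD^A_sf\leq C(\eps)\DD(f)$.
\item There are absolute constants $\eps\in(0,\frac18]$ and $M$ such that, with $p=\frac12+\eps$,
$$
\bE_p\EE\sum_{K:\,|K|>M}\ \sum_{s\in K}\widetilde D^A_sf\leq\tfrac18\DD(f).
$$
\end{enumerate}
\end{prp}

\begin{proof}
We first break a long move at a strand $s$ of length $\ell$ into steps between close graphs. If $\ell\leq2$, one step suffices. Otherwise, let $\alpha$ be the first half-edge of $s$. To \emph{advance} $b$ is to slide it, together with the edge of $\alpha$, past the next vertex of $s$:
$$
\{x,b,\alpha\},\ \{\bar\alpha,z,u\},\ \{\bar u,z',u'\}\quad\longmapsto\quad\{x,z,u\},\ \{\bar u,b,\alpha\},\ \{\bar\alpha,z',u'\},
$$
where $u$ continues along $s$. We advance $b'$ from the other end in the same way. Advance $b$ and $b'$ alternately, $\ell-2$ times in total, so that a single vertex separates their nodes. Exchange $b$ and $b'$, and then undo the advances with $b$ and $b'$ in each other's place. This realizes the long move. Each intermediate graph differs from the first in boundedly many triples, so all of them have comparable probabilities.

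Number the steps $t=1,2,\dots$ from the nearer end of the sequence. By Cauchy--Schwarz, the squared difference of $f$ over the long move is at most $C$ times the sum of the squared differences over the steps, weighted by $t^{1.1}$. In both (1) and (2), each long move carries a coefficient $\zeta\geq0$, which is the same for the move and for its inverse. The second half of the sequence is the first half of the sequence of the inverse move, run backwards. So we only need to count the steps up to and including the exchange.

Before step $t$, the half-edges $b$ and $b'$ have advanced $i=\lceil\frac{t-1}2\rceil$ and $j=\lfloor\frac{t-1}2\rfloor$ times. The edges of $s$ still form an open path of length $\ell$, and $b$ and $b'$ are attached to it at distances $i$ and $j$ from its ends. The kernel is unchanged up to isomorphism. The strands of $d$ and $d'$ have been extended by $i$ and $j$ edges, and the strand between the two nodes has lost $i+j$ edges.

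The \emph{moving node} of a step is the node of the half-edge being advanced, or that of $b$ for the exchange. Define
$$
\Omega(\Gamma,A,v)=\sum\zeta\,t^{1.1},
$$
where the sum is over all long moves and all $t$ such that the graph before step $t$ is $\Gamma$ and the moving node is $v$. Such a step leads to a graph that is $a$-close to $\Gamma$ for an edge $a$ at $v$. By \eqref{eq_close}, the left-hand sides of (1) and (2) are therefore at most
\begin{equation}\label{eq_cong}
C\,\DD(f)\,\max_{\Gamma,v}\bE_q\Omega(\Gamma,A,v),
\end{equation}
with $q=p$ in the second case.

From now on $\Gamma$ and $v$ are fixed. Given $A$, there are boundedly many choices for the strand at $v$ that remains of $s$, and for the half-edges $b$ and $b'$ at its ends. Once these choices are made, $t$ determines the long move, because the advances can be undone.

For (1) we have $\zeta=L_s$. The edges counted by $L_s$, together with the open trees hanging from them, form a connected subgraph of $\Gamma$ that contains $v$. It contains boundedly many nodes, so it has bounded cycle rank and boundedly many other open edges meet it. A spanning tree of it is thus almost isolated, for a suitable $k_0$. Hence $t\leq\ell\leq L_s\leq\frac32V(v)$ and $\Omega\leq CV(v)^{3.1}$. Corollary \ref{cor_tree} now gives (1).

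For (2), $\zeta$ is the indicator that the move is preferred and that its kernel has more than $M$ strands. Group the terms of $\Omega$ according to the powers of two $k\leq r$ for which
$$
r\leq t<2r,\qquad k\leq\min(|b|,|b'|,r)<2k ,
$$
where lengths refer to the graph in which the long move starts. We claim that each group has at most $Ck$ terms. This is clear if $k=r$. If $k<r$, then $|d|<2k$ or $|d'|<2k$, because the move is preferred. Now $|d|$ is the length of the corresponding strand in $\Gamma$ minus $i$, or minus $i+j$ if $d$ and $d'$ end the same strand. So each value of $|d|$ allows at most two values of $t$. The same holds for $|d'|$, which proves the claim.

If the group $(r,k)$ is non-empty, then the following events occur in $(\Gamma,A)$.
\begin{itemize}
\item There are three edge-disjoint open paths from $v$, of lengths at least $r/2-1$, $r/2-1$ and $k-1$. Two of them run along $s$, and the third starts with $b$ or $b'$.
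\item We have $R(v)\geq r/2$. Indeed, at most four other open edges meet the tree formed by $s$ and the trees hanging from it.
\item The cluster of $v$ has more than $M$ edges.
\end{itemize}
If $r\leq2\eps^{-7/5}$, then Lemma \ref{lem_arm} and the van den Berg--Kesten inequality bound the probability of the first event by $Cr^{-10/7}k^{-5/7}$. The groups with this value of $r$ then contribute at most
$$
Cr^{1.1}\sum_{k}k\cdot r^{-10/7}k^{-5/7}\leq Cr^{1.1-8/7}=Cr^{-3/70}
$$
to $\bE_p\Omega$. If $r>2\eps^{-7/5}$, then the second event and Corollary \ref{cor_tree} give the bound $Cr^{2.1-3}\leq Cr^{-3/70}$.

Finally, choose $M=M(\eps)$ so large that the third event forces an open path from $v$ of length at least $1/\eps$. By Lemma \ref{lem_arm}, the contribution of any $r$ is then also at most $C\eps r^{2.1}$. Altogether,
$$
\bE_p\Omega\leq C\sum_{r=1,2,4,\dots}\min\big(r^{-3/70},\,\eps r^{2.1}\big),
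$$
where $C$ does not depend on $\eps$. This tends to $0$ with $\eps$, so (2) follows from \eqref{eq_cong}.
\end{proof}

Preferred moves are enough, up to an error that does not involve $\Lambda_m$.

\begin{lem}\label{lem_pref}
Let $K$ be a kernel and let $\EE_K$ be the expectation when $K$ is resampled. Then
$$
\Var_Kf\leq C\,\EE_K\sum_{s\in K}D^A_sf+2\Lambda_m\,\EE_K\sum_{s\in K}\widetilde D^A_sf .
$$
\end{lem}

\begin{proof}
The group $(\mathbb Z/2)^K$ acts on $X(K)$ by reversing strands. It preserves the measure and the set of preferred moves. Let $\bar f$ be the average of $f$ over this group, so that $\Var_Kf=\EE_K(f-\bar f)^2+\Var_K\bar f$. Reversing one strand is trivial or takes two long moves at that strand. The Poincar\'e inequality on the hypercube therefore bounds the first term by $C\,\EE_K\sum_sD^A_sf$.

The long moves exchanging $b,b'$ and exchanging $d,d'$ lead to graphs that differ by the reversal of $s$. They give the same value of $\bar f$, and at least one of them is preferred. Thus $\Var_K\bar f\leq2\Lambda_m\EE_K\sum_s\widetilde D^A_s\bar f$. By convexity, we can replace $\bar f$ by $f$ on the right.
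\end{proof}

\subsection{Renormalization}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Fix $\eps$, $p$ and $M$ as in Proposition \ref{prp_long}(2). Put $\gamma_k=\prod_{j\leq k}(1-\delta_j)$, which is a non-increasing sequence in $[\frac12,1]$, and define
$$
\Psi(A)=\EE\sum_{K\text{ kernel of }(\Gamma,A)}\gamma_{|K|}\Var_Kf .
$$
Then $\Var f\leq2\Psi(E)$. Let $e\in A$. If $e$ lies on a strand $s(e)$ of a kernel $K$, we apply Corollary \ref{cor_edge} in $X(K)$ and multiply by $\gamma_{|K|-1}$. The kernels that replace $K$ have fewer strands, and all other kernels are unchanged (see Section \ref{sec_kernel}). Hence
\begin{equation}\label{eq_step}
\Psi(A)\leq\Psi(A\setminus\{e\})+C\,\EE\sum_{d(s,s(e))\leq r_0}D^A_sf ,
\end{equation}
where the sum is empty if $e$ lies on no strand.

Give the edges independent uniform marks in $[0,1]$, and delete those with marks above $p$ in decreasing order of their marks. Conditionally on $e$ having mark $q>p$, the set $A$ just before $e$ is deleted has law $\bP_q(\,\cdot\mid e\in A)$. A given strand $s$ appears in \eqref{eq_step} for exactly $L_s$ edges $e$. Summing \eqref{eq_step} over the deletions and averaging over the marks therefore gives
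$$
\Var f\leq C\int_p^1\bE_q\EE\sum_sL_sD^A_sf\,\frac{dq}q+2\,\bE_p\EE\sum_K\Var_Kf .
$$
In the last term, we use $\Var_Kf\leq\Lambda_M\EE_K\sum_sD^A_sf$ if $|K|\leq M$, and Lemma \ref{lem_pref} otherwise. Since $L_s\geq1$, Proposition \ref{prp_long} yields
$$
\Var f\leq\big(C_*+\tfrac12\Lambda_m\big)\DD(f),
$$
where $C_*$ depends only on the absolute constants $\eps$ and $M$. This holds for all patterns and all $E$ with $|E|\leq m$, so $\Lambda_m\leq C_*+\frac12\Lambda_m$. As $\Lambda_m$ is finite, we conclude that $\Lambda_m\leq2C_*$.
\end{proof}

\section{The spectral gap of the (labelled) modular pants graph}

\subsection{The random walk}

\begin{proof}[Proof of Theorem A]
Let $m=3g-3$ and take the empty pattern. The isomorphism classes in $X(E)$ are the vertices of $\MP$. The uniform measure projects to the measure $\pi$ proportional to $1/|\Aut\Gamma|$, where automorphisms act on half-edges.

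Consider the chain on $X(E)$ that picks a uniform edge and, if it is not a loop, redistributes the four adjacent half-edges over its two ends in one of the six ways, uniformly. It projects to the random walk on $\MP$. It is an average of orthogonal projections, so it is reversible and its spectrum is non-negative. On functions of the isomorphism class, its Dirichlet form equals $\DD(f)/(12m)$. By Theorem \ref{thm_main}, the gap is at least $c/g$, and hence so is the conductance.

The upper bound is obtained as in \cite{GK,Li}. The set of graphs with a loop has measure tending to $1-1/e$ \cite[Theorem 9.5]{JLR}. To leave this set, the walk has to pick the edge adjacent to a given loop, which has probability $1/m$. So the conductance, and hence the gap, is at most $C/g$.

Finally, the mixing time is at most a constant times $\log(4/\min\pi)$ divided by the gap \cite[Chapter 12]{LP}, and $\min\pi\geq1/(2m)!$.
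\end{proof}

\subsection{Labelled graphs and the counting measure}

To deal with vertex labels, we use the theorem of Caputo, Liggett and Richthammer \cite{CLR} on the interchange process. It states that for a connected graph $G$ on $\{1,\dots,n\}$, a function $F$ on the symmetric group and a uniform permutation $\sigma$,
\begin{equation}\label{eq_clr}
\lambda_1(G)\Var F(\sigma)\leq\frac12\sum_{\text{edges }ij}\EE\big(F(\sigma\circ(i\,j))-F(\sigma)\big)^2 .
\end{equation}

\begin{proof}[Proof of Theorem B]
We may assume that $n$ is large. Let $m=3n/2$ and let $\TT$ consist of all subsets of size $1$ or $2$. If $\Gamma$ has $Y$ short cycles and its automorphisms induce $a(\Gamma)$ permutations of the vertices, then $|\Aut\Gamma|=2^Ya(\Gamma)$. So $\PP$ and the uniform measure on $\WW_n$ induce the same law on isomorphism classes, proportional to $1/a(\Gamma)$.

For $f$ on $\WW_n$, define $\DD(f)$ by the same formula as before, using the uniform measure. A move changes the neighbourhoods of at most four vertices. If it changes the graph, its edge is incident to one of these. Adjacent vertices of $\WW_n$ are therefore related by boundedly many moves, and the lower bounds will follow from $\Var f\leq C\,\DD(f)$.

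Let $\bar f(G)$ and $u(G)$ be the mean and the standard deviation of $f(\sigma G)$ for a uniform relabelling $\sigma$. Then
$$
\Var f=\Var\bar f+\Var u+(\EE u)^2 .
$$
Both $\bar f$ and $u$ depend only on the isomorphism class. Since relabelling commutes with moves, $\DD(\bar f)$ and $\DD(u)$ are at most $\DD(f)$. So Theorem \ref{thm_main} bounds the first two terms by $C\,\DD(f)$. The labels at the two ends of an edge are exchanged by two moves at that edge. Hence \eqref{eq_clr} and Cheeger's inequality give $\EE[u^2/\rho]\leq C\,\DD(f)$. By Lemma \ref{lem_moments}(2),
$$
(\EE u)^2\leq\EE\rho\cdot\EE[u^2/\rho]\leq C\,\DD(f).
$$

For the upper bounds, take the set of graphs with a loop again. By Lemma \ref{lem_moments}(1), this set and its complement both have density at least $c$, and at most four moves leave it from any of its elements. Thus $c\leq\lambda_1(\WW_n)\leq2h(\WW_n)\leq C$.
\end{proof}

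\begin{cor}\label{cor_count}
There is a $c>0$ such that the following holds for every $\delta>0$ and all sufficiently large $g$. If a set $S$ contains a proportion between $\delta$ and $\frac12$ of the vertices of $\MP$, then at least $c|S|$ Whitehead moves lead from $S$ to its complement.
\end{cor}

\begin{proof}
By a theorem of Wormald (see \cite[Theorem C]{PP} and its proof), the number of isomorphism classes of cubic multigraphs on $n$ vertices is asymptotic to the number of labelled ones divided by $n!$. Almost all of the labelled ones are connected, by the proof of Lemma \ref{lem_moments}. So the mean of $1/a(\Gamma)$ over the vertices of $\MP$ tends to $1$. The law used in the previous proof is therefore pointwise at most $1+o(1)$ times the normalized counting measure, and is within $o(1)$ of it in total variation. Now apply Theorem \ref{thm_main} to the indicator of $S$.
\end{proof}

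\subsection{Metric graphs}

\begin{proof}[Proof of Theorem C]
Regard $f$ as a function of a uniform $\Gamma\in X(E)$ and of independent exponential lengths $\ell=(\ell_a)_{a\in E}$. Let $F(\Gamma)=\EE_\ell f(\Gamma,\ell)$. The exponential law, and hence any product of copies of it, has Poincar\'e constant $4$. So
$$
\Var f\leq4\,\EE|\nabla f|^2+\Var F .
$$
Integration by parts in $\ell_a$ gives
$$
F(\Gamma)=\EE_\ell\big[f(\Gamma,\ell)|_{\ell_a=0}\big]+\EE_\ell\big[\partial_af(\Gamma,\ell)\big].
$$
A move at $a$ does not change the first term, because the two orthants are glued along the face $\ell_a=0$. It follows that $\DD(F)\leq16\,\EE|\nabla f|^2$, and Theorem \ref{thm_main} completes the proof.
\end{proof}

\end{document}
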